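\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cg}{\underline{c}}
\newcommand{\cz}{\overline{c}}
\newcommand{\chz}{c_{_{\rm HZ}}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{From Polar Products to the Equivalence of Symplectic Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on centrally symmetric convex bodies in $\R^{2n}$ any two normalized symplectic capacities, the Gromov width included, differ by a factor smaller than $7$, whatever the dimension. This answers the symmetric case of the question whether all capacities are asymptotically equivalent on convex bodies. For an arbitrary convex body we bound the Gromov width from below in terms of Lagrangian chords. We also show that $K\times K^\circ$ has Gromov width at least $2+2/n$ whenever $K\subset\R^n$ has its centroid at the origin, with equality for the simplex.
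\end{abstract}

\section{Introduction and Main Results}

For a centrally symmetric convex body $K\subset\R^n$, all normalized symplectic capacities of $K\times K^\circ$ are now known to be equal. Our aim is to show that this remains true, up to an absolute constant, for every centrally symmetric convex body in phase space, with no product structure assumed. The key step is to find a large Lagrangian graph inside the body. A nonlinear shear along this graph then carries a polar product of comparable capacity into the body.

We begin with the background.

\subsection{Symplectic Capacities}

We work in $\R^{2n}=\R^n_q\times\R^n_p$ with the form $\omega=\sum dp_i\wedge dq_i$, so that
\[
\omega\bigl((q,p),(\xi,\eta)\bigr)=p\cdot\xi-q\cdot\eta .
\]
A \emph{normalized symplectic capacity} is a monotone function of subsets of $\R^{2n}$ with two properties. It is multiplied by $|a|$ under diffeomorphisms that multiply $\omega$ by $a$, and it takes the value $\pi r^2$ on both the ball $B^{2n}(r)$ and the cylinder $B^2(r)\times\R^{2n-2}$. Every such capacity lies between the \emph{Gromov width} $\cg$ and the \emph{cylindrical capacity} $\cz$. Here $\cg(X)$ is the supremum of the capacities of balls that embed symplectically in $X$, and $\cz(X)$ is the infimum of the capacities of cylinders in which $X$ embeds. The Hofer--Zehnder capacity $\chz$ is normalized, and on a smooth convex body it is the least action of a closed characteristic on the boundary~\cite{HZ}.

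A convex body is a compact convex set with non-empty interior. If $0\in\inte K$, we write $K^\circ$, $h_K$ and $g_K$ for the polar body, the support function and the gauge of $K$.

\subsection{Polar Products and the Mahler Conjecture}

Artstein-Avidan, Karasev and Ostrover~\cite{AKO} proved that
\begin{equation}\label{eq:AKO}
\chz(K\times K^\circ)=\cz(K\times K^\circ)=4\qquad\text{whenever }K=-K .
\end{equation}
They deduced that Viterbo's conjectured inequality $c(X)^n\le n!\,{\rm Vol}(X)$ for convex bodies~\cite{V} implies Mahler's conjectured bound ${\rm Vol}(K\times K^\circ)\ge 4^n/n!$. Without symmetry, the sharp lower bound for $\chz(K\times K^\circ)$ is $2+2/n$, as shown by Akopyan, Balitskiy, Karasev and Petrova~\cite{ABKP}.

The two conjectures have since had opposite fates. Haim-Kislev and Ostrover~\cite{HKO} disproved Viterbo's with a non-symmetric example; the centrally symmetric case is open (see~\cite[Question 22]{CT}). Mahler's was settled in 2026 in a series of preprints by OpenAI~\cite{OA1,OA2,OA3}. The last of these strengthens~\eqref{eq:AKO} to
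\begin{equation}\label{eq:OA}
\cg(K\times K^\circ)=4\qquad\text{whenever }K=-K .
\end{equation}

\subsection{The Equivalence Problem}

By~\cite{HKO}, normalized capacities do not all coincide on convex bodies. The following older and weaker question survives that counterexample. It is Question~1.3 in~\cite{GO}, where it is traced to~\cite{Her,CHLS,O}.

\begin{question}\label{ques}
Is the ratio $\cz(X)/\cg(X)$ bounded by an absolute constant, over all $n$ and all convex bodies $X\subset\R^{2n}$?
\end{question}

John's theorem bounds the ratio by $4n^2$ in general~\cite{V}, and by $2n$ when $X=-X$. The closest earlier result is due to Gluskin and Ostrover. For a convex body $X$ with $0\in\inte X$, put
\[
\ell(u)=\max_{x\in X}\omega(x,u),\qquad
\frac1{c_J(X)}=\max\{\omega(u,u')\ :\ \ell(u)\le1,\ \ell(u')\le 1\}.
\]
They proved~\cite[Theorem 1.6]{GO} that
\begin{equation}\label{eq:GO}
c_J(X)\le\chz(X)\le\cz(X)\le4\,c_J(X)\qquad\text{whenever }X=-X .
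\end{equation}
The first inequality was improved by a factor $2+1/n$ in~\cite{AK}. These estimates give no lower bound for the Gromov width. Moreover, such a bound cannot come from linear maps, since the largest linearly embedded ball may be smaller than $\cg(X)$ by a factor of order $\sqrt n$~\cite[Theorem 1.8]{GO}.

\subsection{Main Results}

Our main result answers Question~\ref{ques} for centrally symmetric bodies.

\begin{theorem}\label{thm:main}
For every $n$ and every centrally symmetric convex body $X\subset\R^{2n}$,
\[
\cz(X)\le(4+2\sqrt2)\,\cg(X).
\]
In particular, any two normalized capacities of $X$ differ by a factor smaller than $7$.
\end{theorem}

It is a consequence of the following lower bounds.

\begin{theorem}\label{thm:width}
If $X\subset\R^{2n}$ is a convex body with $X=-X$, then
\[
\cg(X)\ge\tfrac14\,\chz(X)\qquad\text{and}\qquad\cg(X)\ge(2-\sqrt2)\,c_J(X).
\]
\end{theorem}

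\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Combine $\cz\le4c_J$ from~\eqref{eq:GO} with the second bound of Theorem~\ref{thm:width}, and note that $4/(2-\sqrt2)=4+2\sqrt2$.
\end{proof}

The method applies to arbitrary convex bodies once closed characteristics are replaced by chords with endpoints on an affine Lagrangian subspace $L$. The corresponding quantity $c_L(X)$ is defined in Section~\ref{sec:chords}.

\begin{theorem}\label{thm:general}
Let $X\subset\R^{2n}$ be any convex body.
\begin{itemize}
\item[(i)] For every affine Lagrangian subspace $L$ meeting $\inte X$, one has $\cg(X)\ge\frac{\sqrt2-1}{2}\,c_L(X)$.
\item[(ii)] If $X$ is invariant under an affine anti-symplectic involution, then $\chz(X)\le10\,\cg(X)$.
\item[(iii)] One has $\cz(X)\le\bigl(16\log_2(2n+1)+9\bigr)\chz(X)$.
\end{itemize}
\end{theorem}

Part (ii) covers, for instance, all convex bodies invariant under the time reversal $(q,p)\mapsto(q,-p)$. On these, by (iii), all normalized capacities agree up to a factor $O(\log 2n)$.

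For polar products we obtain a sharp extension of~\eqref{eq:AKO} and~\eqref{eq:OA} to non-symmetric bodies.

\begin{theorem}\label{thm:polar}
Let $K\subset\R^n$ be a convex body with $0\in\inte K$, and suppose that $-\beta K\subset K$ for some $\beta\in(0,1]$. Then
\[
\cg(K\times K^\circ)\ge2(1+\beta).
\]
In particular, if $K$ or $K^\circ$ has its centroid at the origin, then $\cg(K\times K^\circ)\ge2+2/n$. Equality holds when $K$ is a simplex with centroid at the origin.
\end{theorem}

\begin{remark}
Two stronger statements are not proved here. One is Question~\ref{ques} for bodies with no symmetry, where Theorem~\ref{thm:general}(iii) reduces the problem, up to a logarithm, to comparing $\cg$ with $\chz$. The other is Theorem~\ref{thm:main} with constant $1$, which would contain Viterbo's conjecture for symmetric bodies.
\end{remark}

\noindent{\bf Structure of the paper:}
Section~\ref{sec:chords} recalls the isoperimetric description of $\chz$ and introduces $c_L$. Section~\ref{sec:facts} contains the two geometric ingredients: the Lagrangian graph, and a ball in a non-symmetric Lagrangian product. The theorems above are deduced in Section~\ref{sec:proofs}.

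\section{The Hofer--Zehnder Capacity and Lagrangian Chords}\label{sec:chords}

Throughout, $X\subset\R^{2n}$ is a convex body with $0\in\inte X$, and all paths are Lipschitz. The function $\ell$ is convex, positively homogeneous, and comparable to the Euclidean norm. The \emph{length} and the \emph{action} of a path $z=(q,p)$ are
\[
\ell(z)=\int\ell(\dot z)\,dt,\qquad A(z)=\int p\cdot dq .
\]
We use Clarke's dual action principle~\cite{Cl} in the following form (see~\cite{AO,AK}). It is usually stated for smooth strictly convex bodies. It extends to all convex bodies because both sides are monotone and $2$-homogeneous in $X$.

\begin{theorem}\label{thm:clarke}
One has $\chz(X)=\inf\ell(z)^2/\bigl(4A(z)\bigr)$, the infimum being taken over closed paths with $A(z)>0$.
\end{theorem}

Let $L$ be an affine Lagrangian subspace that meets $\inte X$. After an affine symplectic change of coordinates we may, and always do, assume that $L=\{q=0\}$ and $0\in\inte X$.

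\begin{definition}
A \emph{chord} is a path with both endpoints on $L$. We set
\[
c_L(X)=\inf\frac{\ell(z)^2}{4A(z)},
\]
the infimum being taken over chords with $A(z)>0$.
\end{definition}

This is a positive finite number. It does not depend on the coordinates: $A(z)$ is the symplectic area enclosed by $z$ and a segment in $L$, and moving the origin along $L$ does not change the length of a chord. It is the dual-action form of the coisotropic capacity of Lisi and Rieser~\cite{LR}, which on convex bodies is the least action of a characteristic chord~\cite{JL}. We need only the definition.

If $z$ is a closed path, or a chord starting at the origin, integration by parts gives
\begin{equation}\label{eq:double}
A(z)=\frac12\iint_{s<t}\omega\bigl(\dot z(s),\dot z(t)\bigr)\,ds\,dt .
\end{equation}

The next lemma rests on the familiar device of doubling a path by a symmetry (compare~\cite{AKO,AK}).

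\begin{lemma}\label{lem:doubling}
If $X$ is invariant under $x\mapsto-x$, or under $R(q,p)=(-q,p)$, then $c_L(X)\ge\frac12\chz(X)$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:doubling}}]
Let $z\colon[0,1]\to\R^{2n}$ be a chord with $A(z)>0$. In the first case, translate it along $L$ so that $z(1)=-z(0)$, which changes neither length nor action, and follow it by $-z$. In the second case, follow it by $Rz$ traversed backwards; here $\ell(-Ru)=\ell(u)$, because $R$ is anti-symplectic and preserves $X$. Either way we get a closed path of length $2\ell(z)$ and action $2A(z)$, and Theorem~\ref{thm:clarke} applies.
\end{proof}

\section{Two Geometric Facts}\label{sec:facts}

For a convex body $T\subset\R^n_p$ with $0\in\inte T$, we write
\[
S_T=T^\circ\cap(-T^\circ)\subset\R^n_q .
\]
If $T=-T$, this is simply $T^\circ$.

\subsection{First Geometric Fact}

In this subsection $T=\{p:(0,p)\in X\}$ is the section of $X$ by $L$, and $S=S_T$.

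\begin{theorem}\label{thm:graph}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\lambda=(\sqrt2-1)\,c_L(X)$;
\item[(b)] $X=-X$ and $\lambda=\frac12\,c_L(X)$;
\item[(c)] $X=-X$ and $\lambda=(2-\sqrt2)\,c_J(X)$.
\end{itemize}
Then for every $\mu\in(0,\lambda)$ there is a smooth function $f$ on $\inte(\mu S)$ such that $(q,\nabla f(q))\in X$ for all $q\in\inte(\mu S)$. Consequently,
\begin{equation}\label{eq:reduction}
\cg(X)\ge\frac\lambda4\,\cg(S\times T).
\end{equation}
\end{theorem}

We obtain $f$ from a minimal action function, as in the construction of Ma\~n\'e's potential (see~\cite{CIPP}). The point is to show that this function is finite. For a path $z=(q,p)$, put
\[
B(z)=-\int q\cdot dp .
\]
This quantity is additive under concatenation and invariant under translations along $L$. For a chord it equals $A(z)$. We say that $z$ \emph{lies over} a set $U\subset\R^n_q$ if $q(t)\in U$ for all $t$.

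\begin{lemma}\label{lem:lift}
For every $\xi\in\lambda S$ there are vectors $u^+=(\xi,\eta^+)$ and $u^-=(-\xi,\eta^-)$ with $\ell(u^\pm)\le\lambda$. If $X=-X$, one may take $u^-=-u^+$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:lift}}]
Since $h_T(\xi)\le\lambda$, the linear functional $(0,p)\mapsto p\cdot\xi$ on $L$ is dominated by $\lambda g_X$. By the Hahn--Banach theorem it extends to $\R^{2n}$ with the same bound. The extension has the form $\omega(\,\cdot\,,u^+)$ with $u^+=(\xi,\eta^+)$, and the bound says that $\ell(u^+)\le\lambda$. The same argument applies to $-\xi\in\lambda S$. If $X=-X$, then $\ell$ is even.
\end{proof}

\begin{lemma}\label{lem:finite}
In each of the cases (a), (b), (c) there is a constant $C$ such that $B(z)\le\ell(z)+C$ for all paths $z$ lying over $\lambda S$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:finite}}]
Fix $\delta>0$, to be chosen below. Terms written $O(1)$ are bounded independently of $z$. Cut $z$ into consecutive arcs $z_1,\dots,z_m$ of length $\delta$ and a final arc of length less than $\delta$. Since $\lambda S$ is bounded, the final arc contributes $O(1)$ to $B(z)$. So we may assume $m\ge1$.

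Let the projection of $z_i$ to $\R^n_q$ run from $q_{i-1}$ to $q_i$. For $0\le i\le m$, choose $u_i^\pm=(\pm q_i,\eta_i^\pm)$ by Lemma~\ref{lem:lift}, with $u_i^-=-u_i^+$ in cases (b) and (c). We complete $z_i$ to a chord $\gamma_i$ made of three pieces: the segment from $0$ to $u^+_{i-1}$, then the appropriate translate of $z_i$ along $L$, and then a segment with displacement $u_i^-$. Computing $B$ on each piece gives
\[
A(\gamma_i)=B(z_i)-\tfrac12\,q_{i-1}\cdot\eta^+_{i-1}-\tfrac12\,q_i\cdot\eta_i^-,
\qquad \ell(\gamma_i)\le2\lambda+\delta .
\]
Summing over $i$, we obtain
\begin{equation}\label{eq:sum}
B(z)=\sum_{i=1}^m\bigl(A(\gamma_i)+a_i\bigr)+O(1),
\qquad a_i=\tfrac12\,q_i\cdot(\eta_i^++\eta_i^-).
\end{equation}
As $m\delta\le\ell(z)$, it suffices to choose $\delta$ so that $A(\gamma_i)+a_i\le\delta$ for all $i$.

\emph{Case (a).} The number $a_i$ is the action of the chord with two straight edges, first $u_i^-$ and then $u_i^+$. This chord has length at most $2\lambda$. With $\delta=2\sqrt2\,\lambda$, the definition of $c_L$ gives
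\[
A(\gamma_i)+a_i\le\frac{(2\lambda+\delta)^2+(2\lambda)^2}{4c_L(X)}
=\frac{(\sqrt2+1)\lambda}{c_L(X)}\,\delta=\delta .
\]

\emph{Case (b).} Now $a_i=0$, and with $\delta=2\lambda$ we get
\[
A(\gamma_i)\le\frac{(2\lambda+\delta)^2}{4c_L(X)}=\frac{2\lambda}{c_L(X)}\,\delta=\delta .
\]

\emph{Case (c).} Again $a_i=0$. Insert the bound $\omega(u,u')\le\ell(u)\ell(u')/c_J(X)$ into~\eqref{eq:double}, noting that two times on the same straight piece contribute nothing. With $\delta=\sqrt2\,\lambda$ this gives
\[
A(\gamma_i)\le\frac{\lambda^2+2\lambda\delta+\delta^2/2}{2c_J(X)}
=\Bigl(1+\frac1{\sqrt2}\Bigr)\frac{\lambda}{c_J(X)}\,\delta=\delta .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:graph}}]
Let $U=\inte(\lambda S)$. For $q\in U$ define
\[
f_0(q)=\inf\bigl(\ell(z)-B(z)\bigr),
\]
where $z$ ranges over the paths lying over $U$ whose projection runs from $0$ to $q$. By Lemma~\ref{lem:finite}, $f_0$ is finite. Appending a segment with displacement $s(\xi,\eta)$, where $s>0$ and $q+s\xi\in U$, shows that
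\begin{equation}\label{eq:append}
f_0(q+s\xi)\le f_0(q)+s\,\ell(\xi,\eta)+s\,q\cdot\eta+\tfrac12s^2\,\xi\cdot\eta .
\end{equation}
Taking $\eta=0$, we see that $f_0$ is Lipschitz, hence differentiable almost everywhere. At a point of differentiability, letting $s\to0$ in~\eqref{eq:append} yields
\[
\omega\bigl((q,\nabla f_0(q)),u\bigr)\le\ell(u)=\max_{x\in X}\omega(x,u)\qquad\text{for all }u\in\R^{2n}.
\]
Since $X$ is closed and convex and $\omega$ is non-degenerate, this means that $(q,\nabla f_0(q))\in X$.

Let $\vartheta$ be a smooth even probability density supported in $(\lambda-\mu)S$, and put $f=f_0*\vartheta$ on $\inte(\mu S)$. Then, by convexity,
\[
(q,\nabla f(q))=\int\bigl(q-y,\nabla f_0(q-y)\bigr)\,\vartheta(y)\,dy\in X .
\]
Finally, consider the shear
\[
(q,p)\longmapsto\bigl(q,\;p+\tfrac12\nabla f(2q)\bigr)=\tfrac12\bigl(2q,\nabla f(2q)\bigr)+\tfrac12(0,2p).
\]
It is a symplectic embedding, and the right-hand side shows that it maps $\inte(\frac\mu2S)\times\frac12T$ into $X$. For $a,b>0$ the product $aS\times bT$ is linearly symplectomorphic to $\sqrt{ab}\,(S\times T)$, so that
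\begin{equation}\label{eq:scaling}
\cg(aS\times bT)=ab\;\cg(S\times T).
\end{equation}
Letting $\mu\to\lambda$ proves~\eqref{eq:reduction}.
\end{proof}

\subsection{Second Geometric Fact}

\begin{theorem}\label{thm:product}
Let $T\subset\R^n_p$ be a convex body with $0\in\inte T$ and $-\beta T\subset T$, where $\beta\in(0,1]$. Then
\[
\cg(S_T\times T)\ge2(1+\beta).
\]
\end{theorem}

The case $\beta=1$, which is all that Theorems~\ref{thm:main} and~\ref{thm:width} require, is the lower bound in~\eqref{eq:OA}. The scheme of the proof is also that of~\cite{OA3}: high powers of a planar conformal coordinate produce a ball in a K\"ahler domain, and horizontal primitives place that domain in the product. What we add is an asymmetric planar domain and the estimate for it in Lemma~\ref{lem:planar}. For $\beta=1$ the domain is, up to scaling, the one used in~\cite{OA3}, which goes back to Gross~\cite{Gr}. We give the whole argument.

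Put $\alpha=\pi\beta/(1+\beta)\in(0,\pi/2]$, so that $\alpha=\beta(\pi-\alpha)$. On the unit disc $\D$ define
\[
W(w)=-i\log\frac{1+e^{i\alpha}w}{1+e^{-i\alpha}w},\qquad W(0)=0,
\qquad F(w)=\int_0^w\frac{W(s)}{s}\,ds .
\]
The function $W$ maps $\D$ conformally onto the strip $\{\alpha-\pi<\Re W<\alpha\}$. The strip is starlike about $0$, so
\begin{equation}\label{eq:starlike}
\Re\frac{wW'(w)}{W(w)}>0\qquad\text{on }\D,
\end{equation}
and by Alexander's theorem $F$ maps $\D$ conformally onto a convex domain $D$ (see~\cite[\S2.5]{Du}). The series
\[
F(w)=2\sum_{m\ge1}(-1)^{m-1}\frac{\sin m\alpha}{m^2}\,w^m
\]
converges uniformly on the closed disc, so $D$ is bounded. We have $\partial_\theta\Im F(re^{i\theta})=\Re W(re^{i\theta})$. As $r\to1$, this tends to $\alpha$ for $|\theta|<\pi-\alpha$, and to $\alpha-\pi$ for $\pi-\alpha<|\theta|\le\pi$. Since $F(1)$ is real, it follows that
\begin{equation}\label{eq:height}
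D\subset\{|\Im\zeta|<H\},\qquad H=\alpha(\pi-\alpha).
\end{equation}

We regard $w=F^{-1}(\zeta)$, $W=W(w)$ and $v=\Re W$ as functions of $\zeta=x+iy\in D$. Then $dw/d\zeta=w/W$, where the quotient is holomorphic and non-zero also at the origin. Therefore
\begin{equation}\label{eq:derivatives}
\partial_xv=\Re\frac{wW'(w)}{W}>0,\qquad \partial_x\log|w|=\frac{v}{|W|^2}\quad(\zeta\neq0).
\end{equation}
Every horizontal section of $D$ is an interval, and $|w|\to1$ at both of its ends. Thus $|w|$ has an interior minimum on the section, and there $v=0$. By~\eqref{eq:derivatives}, $v$ vanishes at exactly one point $x_0(y)+iy$ of the section, and $x_0$ is smooth.

For an integer $k\ge1$ define the following smooth functions on $D$:
\[
I_k=|w|^{2k},\qquad
\rho_k=\frac{\Delta I_k}{2k}=\frac{2k|w|^{2k}}{|W|^2},\qquad
P_k(x+iy)=\int_{x_0(y)}^x\rho_k(s+iy)\,ds .
\]
They satisfy
\begin{equation}\label{eq:forms}
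\partial_xI_k=v\rho_k,\qquad dP_k\wedge dy=\rho_k\,dx\wedge dy=i\partial\bar\partial(I_k/k).
\end{equation}

\begin{lemma}\label{lem:planar}
For every $\varepsilon>0$ and all large $k$, the inequalities
\[
-\frac{I_k}{\pi-\alpha}-\varepsilon\le P_k\le\frac{I_k}{\alpha}+\varepsilon
\]
hold throughout $D$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:planar}}]
Fix $\delta\in(0,\alpha)$, and let $\Sigma$ be the closed strip $\{\alpha-\pi+\delta\le\Re W\le\alpha-\delta\}$. Split the integral defining $P_k(\zeta)$ according to whether or not $W\in\Sigma$.

Consider first the part where $W\notin\Sigma$. If $x>x_0(y)$, then $v>\alpha-\delta$ on this part, and $I_k$ increases along the whole interval of integration. By~\eqref{eq:forms} this part contributes between $0$ and $I_k(\zeta)/(\alpha-\delta)$. In the same way, if $x<x_0(y)$, it contributes between $-I_k(\zeta)/(\pi-\alpha-\delta)$ and $0$. Since $I_k<1$ and $\delta$ can be taken arbitrarily small, it remains to show that, for fixed $\delta$, the part where $W\in\Sigma$ tends to $0$ uniformly in $\zeta$ as $k\to\infty$.

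On that part use $v$ as the variable of integration. By~\eqref{eq:derivatives},
\[
\rho_k\,dx=\frac{2k|w|^{2k}}{Q}\,dv,\qquad Q=\Re\bigl(wW'(w)\,\overline W\bigr),
\]
and $v$ ranges over an interval of length at most $\pi$. We claim that $k|w|^{2k}/Q\to0$ uniformly for $W\in\Sigma$. On compact subsets of $\Sigma$ this is clear, because $Q/|w|^2$ is continuous and positive on $\D$ by~\eqref{eq:starlike}. Since $k|w|^{2k}(1-|w|^2)\le1$, the claim will follow once we show that
\begin{equation}\label{eq:tips}
(1-|w|^2)\,Q\to\infty\qquad\text{as }|W|\to\infty\text{ in }\Sigma .
\end{equation}
Solving for $w$ and differentiating, we find
\[
w=\frac{\sin(W/2)}{\sin(\alpha-W/2)},\qquad wW'(w)=\frac{\cos(\alpha-W)-\cos\alpha}{\sin\alpha}.
\]
Write $W=v+it$. On $\Sigma$ we have $\sin(\alpha-v)\ge\sin\delta$ and $|v|\le\pi$, so
\begin{align*}
1-|w|^2&=\frac{2\sin\alpha\,\sin(\alpha-v)}{\cosh t-\cos(2\alpha-v)}\ \ge\ \frac{2\sin\alpha\,\sin\delta}{\cosh t+1},\\[2pt]
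Q\sin\alpha&=t\sinh t\,\sin(\alpha-v)+v\bigl(\cos(\alpha-v)\cosh t-\cos\alpha\bigr)\\
&\ge t\sinh t\,\sin\delta-\pi(\cosh t+1).
\end{align*}
The product of the two lower bounds grows linearly in $|t|$, which proves~\eqref{eq:tips}.
\end{proof}

Now let $b_1,\dots,b_N$ be vectors spanning $\R^n$, and set
\[
\Omega=\{z\in\C^n:\ b_j\cdot z\in D\text{ for all }j\},\qquad
\tau(z)=\sum_{j=1}^NI_k(b_j\cdot z),
\]
where the pairing is extended complex-linearly. The domain $\Omega$ is convex, bounded, and independent of $k$. For $\varepsilon>0$ it carries the K\"ahler form
\[
\sigma=i\partial\bar\partial\varphi_0,\qquad\varphi_0=\tau/k+\varepsilon|z|^2 .
\]
The next lemma is the holomorphic ball principle of~\cite{OA3}, in our normalization.

\begin{lemma}\label{lem:ball}
Let $0<a<1$ and $V=\{z\in\Omega:\tau(z)<a\}$. Every ball of capacity less than $2\pi a$ embeds symplectically in $(V,\sigma)$.
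\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:ball}}]
Since $a<1$, the set $\{\tau\le a\}$ is a compact subset of $\Omega$. The function $\tau$ is a sum of squared moduli of holomorphic functions, it vanishes only at $0$, and $\tau=O(|z|^{2k})$ there.

Fix $0<a_1<a_2<a$. Choose a smooth increasing convex function $\chi$ which is affine with slope $a_2$ near $-\infty$, and equals $e^s$ on a neighbourhood of $[\log a,\infty)$. Then
\[
\varphi=\chi(\log\tau)/k+\varepsilon|z|^2
\]
is strictly plurisubharmonic on $\Omega\setminus\{0\}$, equals $\varphi_0$ near $\partial V$, and satisfies $\varphi\le a_2\log|z|^2+O(1)$ near $0$.

For $0<\kappa\le1$ consider the strictly plurisubharmonic function
\[
\psi_\kappa=a_1\log(|z|^2+\kappa)-M .
\]
Fix $M$ so large that $\psi_\kappa<\varphi-1$ on $\partial V$ for all $\kappa$. Since $a_1<a_2$, there is $r>0$, independent of $\kappa$, such that $B^{2n}(r)\subset V$ and $\psi_\kappa>\varphi+1$ for $0<|z|<r$. Let $\varphi_1$ be a regularized maximum of $\varphi$ and $\psi_\kappa$ which agrees with the maximum wherever they differ by at least $1$. It is smooth and strictly plurisubharmonic on $V$, it equals $\psi_\kappa$ on $B^{2n}(r)$, and it equals $\varphi_0$ outside a compact subset of $V$.

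The forms $i\partial\bar\partial\bigl((1-s)\varphi_0+s\varphi_1\bigr)$, $0\le s\le1$, are K\"ahler, and their $s$-derivative has a compactly supported primitive. By Moser's argument, $(V,\sigma)$ is symplectomorphic to $(V,i\partial\bar\partial\varphi_1)$. The latter contains $(B^{2n}(r),i\partial\bar\partial\psi_\kappa)$. The map
\[
z\longmapsto\sqrt{2a_1/(|z|^2+\kappa)}\;z
\]
identifies this with the standard ball of capacity $2\pi a_1r^2/(r^2+\kappa)$. Let $\kappa\to0$, and then $a_1\to a$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:product}}]
Fix $\nu>0$. Since $S_T$ is the polar of the convex hull of $T\cup(-T)$, we can choose $b_1,\dots,b_N\in T$ such that
\[
\{q:\ |b_j\cdot q|\le1\text{ for all }j\}\subset(1+\nu)S_T .
\]
In particular the $b_j$ span $\R^n$. Take a small $\varepsilon>0$, and then take $k$ as in Lemma~\ref{lem:planar}. For $z=x+iy\in\Omega$ define $\Psi(z)=(q,p)$ by
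\[
q=y,\qquad p=2\varepsilon x+\sum_{j=1}^NP_k(b_j\cdot z)\,b_j .
\]
By~\eqref{eq:forms}, $\Psi^*\omega=\sigma$. For fixed $y$, the variable $x$ ranges over a convex set, and the matrix
\[
\frac{\partial p}{\partial x}=2\varepsilon\,{\rm Id}+\sum_j\rho_k(b_j\cdot z)\,b_j\otimes b_j
\]
is positive definite. Hence $\Psi$ is injective, and so it is a symplectic embedding of $(\Omega,\sigma)$.

We now locate $\Psi(V)$, where $V$ is as in Lemma~\ref{lem:ball}. By~\eqref{eq:height}, $q\in H(1+\nu)S_T$. Next, $g_T(b_j)\le1$ and $g_T(-b_j)\le1/\beta$. Since $\beta(\pi-\alpha)=\alpha$, Lemma~\ref{lem:planar} gives
\[
g_T\bigl(P_k(b_j\cdot z)\,b_j\bigr)\le\frac{I_k(b_j\cdot z)}{\alpha}+\frac\varepsilon\beta,
\]
whatever the sign of $P_k(b_j\cdot z)$. Summing over $j$, we obtain on $V$
\[
g_T(p)\le\frac1\alpha+\frac{N\varepsilon}\beta+2\varepsilon\sup_\Omega g_T(x)\le\frac{1+\nu}\alpha,
\]
provided $\varepsilon$ was chosen small enough. This choice does not depend on $k$. Lemma~\ref{lem:ball} and~\eqref{eq:scaling} therefore give
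\[
(1+\nu)^2\,\frac H\alpha\;\cg(S_T\times T)\ge2\pi a .
\]
Let $a\to1$ and $\nu\to0$, and note that $2\pi\alpha/H=2\pi/(\pi-\alpha)=2(1+\beta)$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:width}}]
Take $L=\{q=0\}$. The section $T$ of $X$ by $L$ is centrally symmetric, so Theorem~\ref{thm:product} with $\beta=1$ gives $\cg(S_T\times T)\ge4$. By~\eqref{eq:reduction}, $\cg(X)\ge\lambda$ in cases (b) and (c) of Theorem~\ref{thm:graph}. Case (c) is the second assertion. Case (b) and Lemma~\ref{lem:doubling} give
\[
\cg(X)\ge\tfrac12c_L(X)\ge\tfrac14\chz(X).\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:general}}]
(i) The section $T$ contains the origin in its interior, so $-\beta T\subset T$ for some $\beta\in(0,1]$. By Theorem~\ref{thm:product}, $\cg(S_T\times T)\ge2$. Now apply case (a) of Theorem~\ref{thm:graph}.

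(ii) The involution fixes the centroid of $X$, which we take as the origin. Its two eigenspaces are complementary and isotropic, hence Lagrangian. In suitable linear symplectic coordinates it is therefore $(q,p)\mapsto(-q,p)$. By (i) and Lemma~\ref{lem:doubling},
\[
\chz(X)\le2c_L(X)\le4(\sqrt2+1)\,\cg(X)\le10\,\cg(X).
\]

(iii) We use the dyadic decomposition of a triangle, as in the classical estimate for the main triangle projection~\cite{KP}. Place the centroid of $X$ at the origin, so that $-X\subset2nX$. The norm $\|u\|=\ell(u)+\ell(-u)$ then satisfies $\|u\|\le(2n+1)\ell(u)$. Let $\Lambda$ be the maximum of $\omega(u,u')$ over $\|u\|,\|u'\|\le1$. For a maximizing pair, the linear functions $\omega(\,\cdot\,,u)$ and $\omega(\,\cdot\,,u')$ have oscillation at most $1$ on $X$ and Poisson bracket $\pm\Lambda$. So $X$ lies in a cylinder over a parallelogram of symplectic area $1/\Lambda$, and $\cz(X)\le1/\Lambda$, as observed in~\cite{GO}.

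Let $z\colon[0,1]\to\R^{2n}$ be a closed path with $\ell(\dot z)\equiv1$. For measurable $E\subset[0,1]$ put $d(E)=\int_E\dot z\,dt$. Since $-d(E)=d([0,1]\setminus E)$, we have $\|d(E)\|\le1$. Denote by $I^-$ and $I^+$ the left and right halves of an interval $I$. If $I$ runs over the dyadic intervals of a fixed length and $\epsilon_I$ are independent random signs, then
\[
\sum_I\omega\bigl(d(I^-),d(I^+)\bigr)
=\mathbb E\;\omega\Bigl(\sum_I\epsilon_I\,d(I^-),\ \sum_I\epsilon_I\,d(I^+)\Bigr)\le4\Lambda,
\]
because each random sum has the form $d(E)-d(E')$. The squares $I^-\times I^+$ with $|I|=1,\frac12,\dots,2^{1-m}$ tile the triangle $\{s<t\}$, apart from a set of area $2^{-m-1}$. On that set the integrand of~\eqref{eq:double} is at most $(2n+1)^2\Lambda$. Taking $m=\lceil2\log_2(2n+1)\rceil$, we get $4A(z)\le(8m+1)\Lambda$. By Theorem~\ref{thm:clarke},
\[
\cz(X)\le1/\Lambda\le(8m+1)\,\chz(X)\le\bigl(16\log_2(2n+1)+9\bigr)\chz(X).\qedhere
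\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:polar}}]
The inclusions $-\beta K\subset K$ and $-\beta K^\circ\subset K^\circ$ are equivalent. For $T=K^\circ$ we have $S_T=K\cap(-K)\subset K$, so the first assertion follows from Theorem~\ref{thm:product}. A convex body in $\R^n$ with centroid at the origin satisfies the hypothesis with $\beta=1/n$, which gives the second.

The matching upper bound for the simplex is known from~\cite{ABKP}; here is a direct check. Let $v_0,\dots,v_n$ be the vertices of $K$, with $\sum v_i=0$. The vertices $w_0,\dots,w_n$ of $K^\circ$ also sum to zero, and they can be labelled so that $w_i\cdot v_j=1$ for $i\ne j$ and $w_i\cdot v_i=-n$. Consider the closed polygon with successive edges
\[
(0,-w_0),\ (v_0,0),\ (0,-w_1),\ (v_1,0),\ \dots,\ (0,-w_n),\ (v_n,0).
\]
For $X=K\times K^\circ$ its length is $2(n+1)$, and its action is $\sum_{i=0}^n(n-i)=n(n+1)/2$. By Theorem~\ref{thm:clarke}, $\cg(X)\le\chz(X)\le2+2/n$.
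\end{proof}

\begin{remark}
For Minkowski billiards with a symmetric norm on an arbitrary table, the constants can be improved. Let $K\subset\R^n_q$ be any convex body, let $T\subset\R^n_p$ be centrally symmetric, and let $r=\max\{s:sT^\circ\subset K-K\}$. When $T$ is the Euclidean unit ball, $r$ is the minimal width of $K$. Then
\[
r\le\cg(K\times T)\le\cz(K\times T)\le2r .
\]
For the lower bound, translate $K$ so that $0\in\inte K$. Then $K^\circ\cap(-K^\circ)\subset2(K-K)^\circ\subset\frac2rT$, and we apply Theorem~\ref{thm:product} with $q$ and $p$ interchanged. For the upper bound we argue as in~\cite[Remark 4.2]{AKO}. A contact point of $rT^\circ$ with the boundary of $K-K$ provides $q_0\in T^\circ$ and $p_0\in T$ with $p_0\cdot q_0=1$ and $h_{K-K}(p_0)=r$. The functions $p_0\cdot q$ and $q_0\cdot p$ are canonically conjugate, and their oscillations on $K\times T$ are $r$ and $2$.
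\end{remark}

\begin{thebibliography}{99}

\bibitem{ABKP} Akopyan, A., Balitskiy, A., Karasev, R., Petrova, A. {\it Elementary approach to closed billiard trajectories in asymmetric normed spaces,} Proc. Amer. Math. Soc. 144 (2016), 4501--4513.

\bibitem{AK} Akopyan, A., Karasev, R. {\it Estimating symplectic capacities from lengths of closed curves on the unit spheres,} arXiv:1801.00242.

\bibitem{AKO} Artstein-Avidan, S., Karasev, R., Ostrover, Y. {\it From symplectic measurements to the Mahler conjecture,} Duke Math. J. 163 (2014), 2003--2022.

\bibitem{AO} Artstein-Avidan, S., Ostrover, Y. {\it A Brunn--Minkowski inequality for symplectic capacities of convex domains,} Int. Math. Res. Not. (2008), rnn044.

\bibitem{CT} Chaidez, J., Tanny, S. {\it The Pu inequality and the Viterbo conjecture with finite symmetry,} arXiv:2610.31906.

\bibitem{CHLS} Cieliebak, K., Hofer, H., Latschev, J., Schlenk, F. {\it Quantitative symplectic geometry,} in: Dynamics, ergodic theory, and geometry, Cambridge Univ. Press, 2007, 1--44.

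\bibitem{Cl} Clarke, F. {\it A classical variational principle for periodic Hamiltonian trajectories,} Proc. Amer. Math. Soc. 76 (1979), 186--188.

\bibitem{CIPP} Contreras, G., Iturriaga, R., Paternain, G. P., Paternain, M. {\it Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values,} Geom. Funct. Anal. 8 (1998), 788--809.

\bibitem{Du} Duren, P. {\it Univalent Functions,} Springer, 1983.

\bibitem{GO} Gluskin, E., Ostrover, Y. {\it Asymptotic equivalence of symplectic capacities,} Comment. Math. Helv. 91 (2016), 131--144; arXiv:1509.01797.

\bibitem{Gr} Gross, R. {\it A conformal Skorokhod embedding,} Electron. Commun. Probab. 24 (2019).

\bibitem{HKO} Haim-Kislev, P., Ostrover, Y. {\it A counterexample to Viterbo's conjecture,} arXiv:2405.16513.

\bibitem{Her} Hermann, D. {\it Non-equivalence of symplectic capacities for open sets with restricted contact type boundary,} Pr\'epublication d'Orsay 32 (1998).

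\bibitem{HZ} Hofer, H., Zehnder, E. {\it Symplectic Invariants and Hamiltonian Dynamics,} Birkh\"auser, 1994.

\bibitem{JL} Jin, R., Lu, G. {\it Coisotropic Hofer--Zehnder capacities of convex domains and related results,} arXiv:1909.08967.

\bibitem{KP} Kwapie\'n, S., Pe{\l}czy\'nski, A. {\it The main triangle projection in matrix spaces and its applications,} Studia Math. 34 (1970), 43--68.

\bibitem{LR} Lisi, S., Rieser, A. {\it Coisotropic Hofer--Zehnder capacities and non-squeezing for relative embeddings,} arXiv:1312.7334.

\bibitem{OA1} OpenAI. {\it The symmetric Mahler conjecture and its equality cases,} preprint, September 22, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI. {\it The Mahler conjecture for general convex bodies,} preprint, September 22, 2026, github.com/openai/math.

\bibitem{OA3} OpenAI. {\it Symplectic balls in symmetric polar products,} preprint, September 22, 2026, github.com/openai/math.

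\bibitem{O} Ostrover, Y. {\it When symplectic topology meets Banach space geometry,} Proceedings of the ICM, Seoul 2014, Vol. II, 959--981.

\bibitem{V} Viterbo, C. {\it Metric and isoperimetric problems in symplectic geometry,} J. Amer. Math. Soc. 13 (2000), 411--431.

\end{thebibliography}
\end{document}
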